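\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\A{{\cal A}}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\HH{{\cal H}}
\def\K{{\cal K}}
\def\cP{{\cal P}}
\def\Q{{\cal Q}}
\def\X{{\cal X}}
\def\fg{{\mathfrak g}}
\def\fp{{\mathfrak p}}
\def\fn{{\mathfrak n}}
\def\fm{{\mathfrak m}}
\def\fz{{\mathfrak z}}
\def\fs{{\mathfrak s}}
\def\SO{{\mathrm{SO}}}
\def\Mob{{\rm\textsf{M\"ob}}}
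\def\eps{\varepsilon}
\def\tn#1{{|\!|\!|#1|\!|\!|}}

\title{\bf Twist additivity for local conformal fields\\ in three or more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the existence of multi-twist primaries in every local conformal quantum field theory in $d\geq3$ dimensions, given by a net of von Neumann algebras or by Wightman fields on the cylinder. For any $k$ primaries of arbitrary tensor type, the theory contains primaries of large spin $\ell$ whose twists tend to the sum of the $k$ twists. At each individual spin there are at least as many as in the generalized free theory, up to $o(\ell^{k-2})$. This was known for two identical scalars under a twist gap assumption. We need a gap assumption only when the limiting twist equals $d$. The argument adapts the restriction to a M\"obius subgroup used in \cite{BDL,LMPR} to prove the split property, with a light ray in place of the time axis.
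\end{abstract}

\section{Introduction}

The twist of a conformal primary field is the difference $\tau=\Delta-\ell$ of its scaling dimension and its spin. For generalized free fields it is additive: by distributing lightlike derivatives over a Wick product of $k$ fields one obtains primaries of arbitrarily large spin $\ell$ and of twist $\tau_1+\dots+\tau_k$. Their number grows like $\ell^{k-2}$.

In $d\geq3$ dimensions, such ``multi-twist'' primaries are expected in every conformal theory, however strongly coupled, with twists that approach the free values as $\ell\to\infty$. The physical picture is that of $k$ excitations which run around a great circle of the sphere $S^{d-1}$ and cease to interact when their angular momenta are large \cite{AM}. The prediction goes back to \cite{Pa,CG}. Its general form was derived from crossing symmetry, at the level of rigour of theoretical physics, in \cite{FKPS,KZ}, and it is the starting point of the analytic conformal bootstrap \cite{CH}. For work at that level on more than two constituents see \cite{HKMQS,KM}.

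The first proof is due to Pal, Qiao and Rychkov \cite{PQR}. For the four-point function of a single scalar field $\phi$, and assuming a twist gap, they showed that there are primaries of unbounded spin with twists tending to $2\Delta_\phi$. In the same setting van Rees \cite{vR} proved that the spectrum and the operator product coefficients at large spin become those of the generalized free field. We are not aware of a proof for constituents with spin, or for more than two constituents. Note that the scalar result cannot be iterated, because the primaries it produces have spin.

Our method comes from a different problem. Longo, Morinelli, Preta and Rehren \cite{LMPR}, extending \cite{BDL}, proved the split property for free fields of any finite helicity. They restrict the conformal representation to the M\"obius group of the time axis, use the commuting rotations to organize the resulting chiral currents, and count these currents. Spectral information about the M\"obius Hamiltonian $L_0$ then yields the independence of separated regions.

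We apply this scheme to the M\"obius group of a light ray. Its commutant contains the twist operator, and below a given twist an irreducible conformal representation consists of finitely many chiral currents. Counting the currents in a $k$-fold tensor product shows that in almost all primaries of large spin the constituents sit at distinct angles. The identity of \cite{BDL} relating $e^{-sL_0}$ to the translations, together with the gap of $L_0$ in $d\geq3$, shows that such constituents become independent. We can therefore create them one at a time by local operators, and so transplant the free primaries into the given theory. Two further ideas are borrowed: the use of almost local creation operators, as in Haag-Ruelle theory \cite{Haag}, and Fredenhagen's analytic function argument for clustering \cite{Fr}.

The result is Theorem \ref{thm:main}. Let $\K$ be any finite sum of irreducible subrepresentations orthogonal to the vacuum. Let $N^0_\ell$ be the number of primaries of twist $\tau$ and highest weight $(\ell,\mu)$ in $\Sym^k\K$. Then the theory has at least
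\[
N_\ell^0-o(\ell^{k-2})
\]
primaries of highest weight $(\ell,\mu)$ and twist $\tau+o(1)$. For $k=2$ this gives every double-twist family, at every sufficiently large spin at which it exists in the free theory. Generalized free fields show that the bound is sharp.

The value $\tau=d$ is special, because the divergence of an almost conserved current is almost primary. For this value only, we assume that twists at large spin do not approach the unitarity bound $d-2$ from above. We also point out that our hypotheses are those of a local Bose theory in Lorentzian signature, whereas \cite{PQR,vR} need only one Euclidean four-point function. We assume neither a stress-energy tensor nor an operator product expansion.

\section{Preliminaries}

\subsection{The conformal group and its representations}

Let $d\geq3$ and let $M=\RR\times S^{d-1}$ be the Lorentzian cylinder. The {\bf conformal group} $\C$ is the covering of $\SO(2,d)_0$ that acts on $M$ and contains $\RR\times\SO(d)$. We identify the elements of its complexified Lie algebra $\fg$ with the operators representing them on smooth vectors. We write $\|\xi\|_s$ for the sum of the norms $\|X_1\cdots X_j\xi\|$, where $0\leq j\leq s$ and the $X_i$ run through a basis of $\fg$. For $g\in\C$ we put $\|g\|=\|\Ad g\|$.

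Let $H$ generate the time translations of $M$, and let $J=J_1,J_2,\dots,J_r$ be the standard Cartan generators of $\SO(d)$. The {\bf twist operator} is
\[
T=H-J.
\]
We write highest weights of $\SO(d)$ as $(\ell,\mu)$, where $\mu=(\mu_2,\dots,\mu_r)$ is a highest weight of $\SO(d-2)$. For $d=3$ there is no $\mu$, and we put $\mu_2=0$. One has $\fg=\fp^-\oplus\CC H\oplus\mathfrak{so}(d)_\CC\oplus\fp^+$, where $\fp^\pm\simeq\CC^d$ changes $H$ by $\pm1$. Let $\fn$ be the span of $\fp^-$ and the positive root vectors of $\SO(d)$. We call a vector {\bf primary} if it is annihilated by $\fn$.

An irreducible unitary representation with $H\geq0$ has a unique primary vector up to a factor. Its energy $\Delta$ and weight $(\ell,\mu)$ determine the representation, whose {\bf twist} is $\Delta-\ell$. The vectors of finite energy form a quotient of $\Sym(\fp^+)\otimes V_{(\ell,\mu)}$, where $V_{(\ell,\mu)}$ is the irreducible $\SO(3)$-module if $d=3$, and in general the irreducible $\SO(d)$-module, with that highest weight. We need the following part of the unitarity bounds.

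\begin{proposition}\label{prop:unit}{\rm\cite{Mack,EHW,Min}.}
The twist of a nontrivial irreducible unitary positive-energy representation is at least $(d-2)/2$. It is at least $d-2$ if $\ell>|\mu_2|$.
\end{proposition}

Since $\fp^+$ raises $H$ by one and changes $J$ by at most one, it follows that
\begin{equation}\label{eq:gap}
H\pm J\geq\tfrac12
\end{equation}
in every such representation.

A general positive-energy representation is a direct integral of irreducible ones. For an interval $I$, let $\cP_\ell(\mu,I)$ be its space of primary vectors of weight $(\ell,\mu)$ and twist in $I$, and let
\[
N_\ell(\mu,I)=\dim\cP_\ell(\mu,I)\leq\infty .
\]

\subsection{The M\"obius groups of the light rays}

Let $S^1\subset S^{d-1}$ be the great circle rotated by $J$, with angle $\varphi$. On $\RR\times S^1$ we use the coordinates $\sigma_\pm=t\pm\varphi$, taken modulo $(2\pi,-2\pi)$. The group $\C$ has two commuting subgroups $\Mob_\pm$, coverings of the M\"obius group, which preserve this surface and act on $\sigma_+$ and $\sigma_-$ respectively.

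For open intervals $I_\pm$ of length less than $2\pi$, let $O(I_+\times I_-)\subset M$ be the double cone with the same tips as the rectangle $I_+\times I_-$. The groups $\Mob_\pm$ act on these double cones by moving the intervals. Comparing tips, one sees that $O(I_+\times I_-)$ and $O(I_+'\times I_-')$ are spacelike separated if
\begin{equation}\label{eq:spacelike}
I_+'-I_+\subset(0,2\pi),\qquad I_-'-I_-\subset(-2\pi,0).
\end{equation}

{\bf Generators.} Let $P\geq0$ and $K\geq0$ generate the translations and the special conformal transformations of $\tan(\sigma_+/2)$, and let $D$ generate its dilations, with signs such that
\[
L_0=\tfrac12(P+K)=\tfrac12(H+J),\qquad L_{\pm1}=\tfrac12(P-K)\pm iD .
\]
The representation of lowest weight $h>0$ has an orthonormal basis $e_n$, $n\geq0$, with
\begin{equation}\label{eq:sl2}
L_0e_n=(h+n)e_n,\qquad L_1e_n=\sqrt{n(2h+n-1)}\,e_{n-1},\qquad L_{-1}=L_1^* .
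\end{equation}
Generators of $\Mob_-$ carry a prime, so that $L_0'=T/2$. We define group elements $r_\theta$, $n_t$, $n'_s$ and a dilation $\Lambda_\ell\in\Mob_+$ by
\[
U(r_\theta)=e^{-i\theta J},\quad U(n_t)=e^{itP},\quad U(n_s')=e^{isP'},\quad U(\Lambda_\ell)^*PU(\Lambda_\ell)=\ell P .
\]
Thus $\Lambda_\ell$ divides $\tan(\sigma_+/2)$ by $\ell$.

Under $\Mob_+$ we have $\fg=\fs\oplus\fz\oplus\fm$. Here $\fs$ is the Lie algebra of $\Mob_+$, its centralizer $\fz$ is that of $\Mob_-\times\SO(d-2)$, and $\fm$ is a sum of doublets. The rotations $r_\theta$ preserve the three summands, and $\Ad\Lambda_\ell$ has the eigenvalues $\ell^{\pm1/2}$ on $\fm$. Moreover $(\ad P)^3=0$, and $(\ad P)^2$ vanishes on $\fz\oplus\fm$.

The root vectors of $\fn$ are $L_1$, some root vectors in $\fz$ (namely $L_1'$ and the positive ones of $\SO(d-2)$), and some in $\fm$. The latter lower $T$ by one. Given $\tau$ and $\mu$, we let $\X_\ell$ be the finite set of the operators
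\begin{equation}\label{eq:X}
T-\tau,\qquad J_a-\mu_a\ \ (a\geq2),\qquad Y\ \ (Y\in\fn\cap\fz),\qquad \ell^{-1/2}Y\ \ (Y\in\fn\cap\fm),
\end{equation}
where $Y$ runs through fixed root vectors. A vector with $J=\ell$ is primary, of weight $(\ell,\mu)$ and twist $\tau$, iff it is annihilated by $L_1$ and $\X_\ell$.

\begin{lemma}\label{lem:BDL}
In a positive-energy representation of $\C$ without invariant vectors,
\[
\|e^{-yP}\xi\|\leq y^{-1/5}\big(\|\xi\|+\|K\xi\|\big)
\]
for all $y>0$ and all smooth $\xi$.
\end{lemma}
\begin{proof}
By \cite{BDL}, in every positive-energy representation of the covering of the M\"obius group,
\[
e^{-2sL_0}=e^{-\tanh(s/2)P}\,e^{-\sinh(s)K}\,e^{-\tanh(s/2)P},\qquad s>0 .
\]
By dilation covariance $\|e^{-yP}e^{-xK}\|$ depends only on $xy$. Hence it equals $\|e^{-sL_0}\|$ when $xy=\sinh^2(s/2)$. Since $L_0\geq1/4$ by \eqref{eq:gap}, it is at most $(xy)^{-1/4}$. Therefore $\|e^{-yP}\xi\|\leq(xy)^{-1/4}\|\xi\|+x\|K\xi\|$. Take $x=y^{-1/5}$.
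\end{proof}

\subsection{Local conformal theories}

We treat bounded observables and Wightman fields together.

\begin{definition}\label{def:theory}
A {\bf local conformal theory} consists of a unitary representation $U$ of $\C$ on a separable Hilbert space $\HH$, and an isotonous net $O\mapsto\A(O)$ of unital $*$-algebras, indexed by the double cones of $M$ and acting on a common dense $U$-invariant domain, with the following properties.
\begin{enumerate}\itemsep0mm
\item {\it Positive energy and vacuum}: $H\geq0$, and there is a $U$-invariant unit vector $\Omega$, unique up to a phase. It lies in the domain.
\item {\it Covariance}: $\alpha_g=\Ad U(g)$ maps $\A(O)$ onto $\A(gO)$.
\item {\it Locality}: the algebras of spacelike separated double cones commute.
\item {\it Reeh-Schlieder property}: $\A(O)\Omega$ is dense in $\HH$.
\item {\it Temperedness}: $[X,a]\in\A(O)$ for $X\in\fg$ and $a\in\A(O)$. For $a_i\in\A(O_i)$, the vector $\alpha_{g_1}(a_1)\cdots\alpha_{g_n}(a_n)\Omega$ depends smoothly on the $g_i$, the derivatives being given by these commutators. As long as the regions $g_iO_i$ stay in a fixed compact set, its norm is bounded by a polynomial in the $\|g_i\|$.
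\end{enumerate}
We write $\omega=(\Omega,\,\cdot\,\Omega)$.
\end{definition}

A local conformal net of von Neumann algebras on $M$ \cite{BGL} gives an example. One takes for $\A(O)$ the elements that are localized in a relatively compact subregion of $O$ and are norm-smooth under $\alpha$. The polynomial algebras of conformally covariant Bose Wightman fields on $M$, cf.\ \cite{LM}, give another. There the bound in 5.\ holds because distributions have finite order on compact sets.

\begin{lemma}\label{lem:RS}
$\A(O)\Omega$ is dense in the space of smooth vectors for every norm $\|\cdot\|_s$.
\end{lemma}
\begin{proof}
Let $O_1\Subset O$, and let $f\in C_0^\infty(\C)$ be supported close to the identity. By Riemann sums, the $\|\cdot\|_s$-closure of $\A(O)\Omega$ contains $U(f)\A(O_1)\Omega$. As $\|U(f)\xi\|_s\leq C_f\|\xi\|$, it contains $U(f)\HH$. Now let $f$ tend to the Dirac measure.
\end{proof}

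\section{Light-ray theory of conformal representations}

In this section locality plays no role. We fix a finite direct sum $\K$ of nontrivial irreducible positive-energy representations, an integer $k\geq2$, a number $\tau>0$ and a weight $\mu$. Constants may depend on these data. The spin $\ell$ is a large integer.

\subsection{Decomposition into chiral currents}

Let $\K_\tau\subset\K$ be the spectral subspace $T\leq\tau$, and let $\E_\ell\subset\K_\tau^{\otimes k}$ be the eigenspace $J=\ell$.

\begin{lemma}\label{lem:dec}
The space $\K_\tau$ is a finite orthogonal sum $\bigoplus_{p=1}^q\D_p$ of irreducible lowest weight representations of $\Mob_+$, on each of which $T$ is constant. The operators in $\X_\ell$ are bounded on $\E_\ell$, uniformly in $\ell$.
\end{lemma}
\begin{proof}
The only root vector of $\fp^+$ that does not raise $T$ is $L_{-1}$. Hence $T$ has finitely many eigenvalues on $\K_\tau$, and the finite energy vectors in each eigenspace form a finitely generated $\CC[L_{-1}]$-module. This proves the first claim.

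The generators of $\SO(d-2)$, as well as $T$ and $L_1'$, map $\K_\tau$ to itself and commute with $\Mob_+$. They are therefore bounded on $\K_\tau$. Let $Y\in\fn\cap\fm$ be a root vector, and let $\K(t,m)\subset\K_\tau$ be the eigenspace $T=t$, $J=m$. Then $Y$ maps $\K(t,m)$ to $\K(t-1,m')$ with $|m-m'|\leq1$. Since $[Y,Y^*]$ lies in the Cartan subalgebra,
\[
\big\|Y|_{\K(t,m)}\big\|^2=\big\|Y^*|_{\K(t-1,m')}\big\|^2\leq\big\|Y|_{\K(t-1,m')}\big\|^2+C(1+|m|).
\]
After finitely many steps we obtain $\|Y|_{\K(t,m)}\|^2\leq C(1+|m|)$. On $\E_\ell$ every tensor factor has $-C\leq m\leq\ell+C$, and the second claim follows.
\end{proof}

Let $e_p$ be the lowest weight vector of $\D_p$ and $h_p$ its weight. We label the basis \eqref{eq:sl2} of $\D_p$ as $e_{p,m}$, by the eigenvalue $m\in\ZZ$ of $J$. With $\TT=\RR/2\pi\ZZ$ and normalized measure $d\theta$, the map $e_{p,m}\mapsto e^{im\theta}$, into the $p$-th component, embeds $\K_\tau$ in $L^2(\TT)\otimes\CC^q$. Accordingly
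\[
\E_\ell\subset L^2(\TT^k)\otimes(\CC^q)^{\otimes k}.
\]
Put $\mathsf m_j=-i\partial/\partial\theta_j$ and $\mathsf L=\sum_je^{-i\theta_j}\mathsf m_j$. By \eqref{eq:sl2}, on the $j$-th factor $L_0$ and $L_{\pm1}$ differ from $\mathsf m_j$ and $e^{\mp i\theta_j}\mathsf m_j$ by bounded operators. In particular
\begin{equation}\label{eq:L}
\|(L_1-\mathsf L)v\|\leq C\|v\|,\qquad v\in\E_\ell .
\end{equation}

\subsection{Counting currents}

Let $0<\delta<1/2$. A point of $\TT^k$ is called {\bf $\delta$-separated} if its entries have mutual distances at least $\delta$. We choose smooth functions $\chi_0$ on $\TT$ and $u$ on $\RR$ with values in $[0,1]$, as follows. The function $\chi_0$ vanishes for $|\theta|\leq\delta$ and equals $1$ for $|\theta|\geq2\delta$. The function $u$ is supported in $[\delta,3]$ and equals $1$ on $[2\delta,2]$. Put
\[
\chi=\prod_{i<j}\chi_0(\theta_i-\theta_j),\qquad u_\ell=\prod_ju(\mathsf m_j/\ell).
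\]
The next lemma says that in most lowest weight vectors the constituents are separated, and each carries a finite fraction of the spin.

\begin{lemma}\label{lem:count}
Let $\Q_\ell=\E_\ell\cap\ker L_1$. There is a constant $C$, independent of $\delta$, such that for large $\ell$ the space $\Q_\ell$ has a subspace $\Q_\ell^\delta$ of codimension at most $C\delta^{1/4}\ell^{k-2}$ on which
\[
\|v-u_\ell\chi v\|\leq C\delta^{1/2}\|v\|.
\]
\end{lemma}
\begin{proof}
For $i\neq j$ let $C_{ij}$ be the Casimir operator $L_0(L_0-1)-L_{-1}L_1$ of the diagonal action on the factors $i$ and $j$. It preserves $\E_\ell$ and $\Q_\ell$. Let $\Q_\ell^\delta$ consist of the vectors of $\Q_\ell$ that lie in the spectral subspace $C_{ij}\geq\delta^{1/2}\ell^2$ for every pair.

The product of the representations of lowest weights $h$ and $h'$ is the sum of those of lowest weights $h+h'+n$, $n\geq0$. Couple the factors of $\D_{p_1}\otimes\dots\otimes\D_{p_k}$ successively, beginning with $i$ and $j$. The lowest weight vectors with $J=\ell$ are then labelled by integers $n_1,\dots,n_{k-1}\geq0$ with a fixed sum $\ell+O(1)$. The inequality $C_{ij}<\delta^{1/2}\ell^2$ forces $n_1\leq\delta^{1/4}\ell+1$. For large $\ell$ there is no such label if $k=2$, and there are at most $C\delta^{1/4}\ell^{k-2}$ if $k\geq3$. This bounds the codimension.

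Up to a bounded operator, $C_{ij}=2L_0^{(i)}L_0^{(j)}-L_{-1}^{(i)}L_1^{(j)}-L_1^{(i)}L_{-1}^{(j)}$. On $\E_\ell$ we thus have
\[
C_{ij}=\big(2-2\cos(\theta_i-\theta_j)\big)\,\mathsf m_i\mathsf m_j+O(\ell),
\]
and the same holds with the factors in the opposite order. Let $R$ be one of the operators $1-\chi_0(\theta_i-\theta_j)$ and $1-u(\mathsf m_i/\ell)$. It follows that $\|RC_{ij}|_{\E_\ell}\|\leq C\delta\ell^2$ for large $\ell$. Hence $\|Rv\|\leq C\delta^{1/2}\|v\|$ for $v\in\Q_\ell^\delta$. Finally, the norm of $v-u_\ell\chi v=(1-u_\ell)v+u_\ell(1-\chi)v$ is at most a finite sum of such terms $\|Rv\|$.
\end{proof}

\subsection{Wave packets}

For a smooth vector $\xi$ in any positive-energy representation, we define an operator on $L^2(\TT)$ by
\[
w_\ell(\xi)f=\ell^{1/2}\int_\TT f(\theta)\,U(r_\theta\Lambda_\ell)\xi\,d\theta .
\]
It sends $e^{im\theta}$ to $\ell^{1/2}E_mU(\Lambda_\ell)\xi$, where $E_m$ is the projection onto $J=m$. For such operators we use the norm
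\[
\tn w=\|w\|+\sum_{X\in\fz}\|Xw\|+\ell^{-1/2}\sum_{X\in\fm}\|Xw\|,
\]
with sums over fixed bases.

\begin{lemma}\label{lem:wave}
There is a constant $C$ such that, for all smooth $\zeta$ and all $\ell\geq1$,
\[
\tn{w_\ell(\zeta)}\leq C\ell^{1/2}\|\zeta\|_1,\qquad\tn{w_\ell(P^3\zeta)}\leq C\|\zeta\|_5 .
\]
\end{lemma}
\begin{proof}
For $X$ in $\fz$ or $\fm$, moving $X$ through $U(r_\theta\Lambda_\ell)$ gives
\[
Xw_\ell(\xi)f=\sum\nolimits_jw_\ell(X_j\xi)(c_jf).
\]
Here the $X_j$ form a basis of $\fz\oplus\fm$, and the functions $c_j$ are $O(1)$ if $X\in\fz$ and $O(\ell^{1/2})$ if $X\in\fm$. This gives the first bound. Since $X_jP^3=P^2(PX_j+3[X_j,P])$, the second follows once we show $\|w_\ell(P^2\zeta)\|\leq C\|\zeta\|_3$.

Let $\xi=P^2\zeta$, $|\theta|\leq\pi$, $V=U(\Lambda_\ell^{-1}r_\theta\Lambda_\ell)$, $\lambda=\ell\sin(\theta/2)$ and $c=\cos(\theta/2)$. Then
\[
VKV^*=\lambda^2P\pm2c\lambda D+c^2K .
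\]
Solving for $P$, we find for every smooth $\eta$ that
\[
|(P\eta,V\xi)|\leq\lambda^{-2}\big(\|\eta\|\|K\xi\|+\|K\eta\|\|\xi\|\big)+2|\lambda|^{-1}|(D\eta,V\xi)|.
\]
Apply this to $\eta=P\zeta$. As $DP\zeta=P(D\pm i)\zeta$, it can be applied once more to the last term. For $|\lambda|\geq1$ this gives $|(\xi,V\xi)|\leq C\lambda^{-2}\|\zeta\|_3^2$. Therefore
\[
\|E_mU(\Lambda_\ell)\xi\|^2\leq\int_\TT|(\xi,V\xi)|\,d\theta\leq C\ell^{-1}\|\zeta\|_3^2
\]
for every $m$. The ranges of the $E_m$ are orthogonal, so the claim follows.
\end{proof}

\begin{lemma}\label{lem:kappa}
Let $\xi_p=P^{14}e_p$. Then $w_\ell(\xi_p)e^{im\theta}=\big(\kappa_p(m/\ell)+o(1)\big)e_{p,m}$, uniformly for $m/\ell$ in compact subsets of $(0,\infty)$, where $\kappa_p$ is smooth and strictly positive on $(0,\infty)$.
\end{lemma}
\begin{proof}
We use the notation \eqref{eq:sl2} with $h=h_p$. The vector $U(\Lambda_\ell)e_0$ is the coherent state
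\[
(1-z^2)^h\sum_{n\geq0}\Big(\frac{\Gamma(2h+n)}{\Gamma(2h)\,n!}\Big)^{1/2}z^ne_n,\qquad z=\frac{\ell-1}{\ell+1}.
\]
For $n=x\ell+O(1)$, its $n$-th coefficient is asymptotic to a positive constant times $\ell^{-1/2}x^{h-1/2}e^{-2x}$. Further, $U(\Lambda_\ell)P^{14}=(P/\ell)^{14}U(\Lambda_\ell)$ and $P=L_0+\frac12(L_1+L_{-1})$. By \eqref{eq:sl2}, each factor $P/\ell$ multiplies this asymptotic expression by $2x$.
\end{proof}

\section{Asymptotic independence of local wave packets}

We now consider a local conformal theory. Fix $0<\delta<1/2$, and put $\delta'=\delta/100$ and $O_\delta=O((-\delta',\delta')\times(-\delta',\delta'))$.

\subsection{Creation operators}

A {\bf creator} is a pair $b=(h,a)$, where $a\in\A(O_\delta)$ and $h$ is a function on $\RR$ such that
\[
|h(t)|\leq Ce^{-c|t|^{1/2}}\quad(c>0),\qquad \widehat h(x)=\int h(t)e^{itx}dt\ \text{ has compact support in }(0,\infty).
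\]
Any $\widehat h$ of Gevrey class $2$ with such a support will do. With an exponent $0<\gamma<1$, to be chosen small, we put
\[
b_\ell=\int_{|t|\leq\ell^\gamma}h(t)\,\alpha_{n_t}(a)\,dt,\qquad b(\theta)=\alpha_{r_\theta\Lambda_\ell}(b_\ell).
\]
Products of these operators and their adjoints are only applied to $\Omega$, and are understood as vector-valued integrals. The operator $b(\theta)$ is localized in the double cone given by
\begin{equation}\label{eq:loc}
|\sigma_++\theta|<4\ell^{\gamma-1},\qquad|\sigma_--\theta|<\delta' .
\end{equation}
By \eqref{eq:spacelike}, for large $\ell$ two such regions are spacelike separated if their angles have distance at least $3\delta'$. By temperedness, a product of a fixed number of these operators maps $\Omega$ to a vector whose norm is bounded by a power of $\ell$. We call a quantity {\bf negligible} if it is $O(\ell^{-n})$ for every $n$, uniformly in the angles.

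Without the truncation we would have $b_\ell\Omega=\widehat h(P)a\Omega$ and, since $P\geq0$, $b_\ell^*\Omega=0$. The decay of $h$ thus gives, with a new $c>0$,
\begin{equation}\label{eq:tail}
\|b_\ell\Omega-\widehat h(P)a\Omega\|_1+\|b_\ell^*\Omega\|\leq Ce^{-c\ell^{\gamma/2}} .
\end{equation}

\begin{lemma}\label{lem:approx}
For every creator, $\tn{w_\ell(b_\ell\Omega)}$ is bounded in $\ell$. For every smooth $e\in\HH$ and $\eta>0$ there is a creator such that, for every $\gamma$,
\[
\limsup_{\ell\to\infty}\tn{w_\ell(b_\ell\Omega)-w_\ell(P^{14}e)}<\eta .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:tail} and Lemma \ref{lem:wave} we may replace $b_\ell\Omega$ by $\widehat h(P)a\Omega$. Let $f$ be the sum of a polynomial and a test function. For $X\in\fg$, on smooth vectors,
\[
Xf(P)=f(P)X+f'(P)[X,P]+\tfrac12f''(P)[[X,P],P].
\]
Hence $f(P)$ preserves the smooth vectors, and
\begin{equation}\label{eq:fP}
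\|f(P)\zeta\|_5\leq C\max_{j\leq10}\,\sup_{x\geq0}\frac{|f^{(j)}(x)|}{(1+x)^{12}}\;\|\zeta\|_{17}.
\end{equation}
Since $x^{-3}\widehat h(x)$ is a test function, the first claim follows from Lemma \ref{lem:wave}.

For the second, let $g_0$ be a Gevrey test function equal to $1$ near $0$. Put $g(x)=g_0(x/n)\big(1-g_0(nx)\big)$ for $x>0$ and $g(x)=0$ otherwise. By \eqref{eq:fP}, $\|P^{11}(1-g(P))e\|_5\to0$ as $n\to\infty$. Fix a large $n$. By Lemma \ref{lem:RS} we can then choose $a\in\A(O_\delta)$ such that $\|P^{11}g(P)(a\Omega-e)\|_5$ is as small as we wish. Take $\widehat h(x)=x^{14}g(x)$ and apply Lemma \ref{lem:wave}.
\end{proof}

Two regions \eqref{eq:loc} with nearby angles are not spacelike separated, even if their $\sigma_+$-intervals are disjoint. The following lemma is a substitute for locality in that situation.

\begin{lemma}\label{lem:far}
For creators $b,b'$ and $|\theta-\theta'|\geq10\ell^{\gamma-1}$, the norm $\|b(\theta)^*b'(\theta')\Omega\|$ is negligible.
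\end{lemma}
\begin{proof}
We may assume $\theta=0$ and $|\theta'|\leq\pi$. Write $B=b(0)$, $B'=b'(\theta')$ and $\xi=B'\Omega$. If $|\theta'|\geq3\delta'$, then $\|B^*\xi\|^2=(B^*\Omega,B'^*B'B^*\Omega)$ by locality, and \eqref{eq:tail} applies.

Otherwise put $\zeta=BB^*\xi$ and $f(s)=(\zeta,e^{isP'}\xi)$, so that $f(0)=\|B^*\xi\|^2$. This function is holomorphic in the upper half-plane, and is bounded there by a fixed power of $\ell$. The $\sigma_+$-intervals of $B$ and $B'$ are disjoint. By \eqref{eq:spacelike}, the translate $B_s'=\alpha_{n_s'}(B')$ therefore commutes with $B^*$ for $s\in[1,2]$ if $\theta'>0$, and for $s\in[-2,-1]$ if $\theta'<0$. On that interval
\[
|f(s)|=|(B_s'^*B^*\xi,B^*\Omega)|\leq C\ell^\nu e^{-c\ell^{\gamma/2}}
\]
for some $\nu$. The harmonic measure of the interval at the point $iy$, $0<y\leq1$, is at least a constant times $y$. By the two-constants theorem, $f(ijy)$ is negligible for $y=\ell^{-\gamma/4}$ and every fixed $j\geq1$. Now, for every $n$,
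\[
\Big|\sum_{j=0}^n(-1)^j\binom njf(ijy)\Big|=\big|\big(\zeta,(1-e^{-yP'})^n\xi\big)\big|\leq y^n\,\|\zeta\|\,\|P'^n\xi\| .
\]
The norm $\|P'^n\xi\|$ is bounded in $\ell$, because $\Mob_-$ commutes with $\Lambda_\ell$ and $n_t$ and is normalized by $r_{\theta'}$. The norm $\|\zeta\|$ is bounded by a power of $\ell$ independent of $n$. Thus $f(0)$ is negligible.
\end{proof}

\begin{lemma}\label{lem:cluster}
Let $b_i,b_i'$, $1\leq i\leq k$, be creators. Let $\theta\in\TT^k$ be $\delta$-separated, let $|\theta_i-\theta_i'|\leq10\ell^{\gamma-1}$, and put $A_i=b_i(\theta_i)^*b_i'(\theta_i')$. There is $\nu$, independent of $\gamma$, such that uniformly in the angles
\[
\omega(A_1\cdots A_k)=\omega(A_1)\cdots\omega(A_k)+O(\ell^{\nu\gamma-1/5}).
\]
\end{lemma}
\begin{proof}
The exponent $\nu$ may increase from line to line. We have $A_i=\alpha_{r_{\theta_i}\Lambda_\ell}(Z_i)$, where
\[
Z_i=b_{i,\ell}^*\,\alpha_{g_i}(b'_{i,\ell}),\qquad g_i=\Lambda_\ell^{-1}r_{\theta_i'-\theta_i}\Lambda_\ell .
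\]
Both $\|g_i\|$ and $\|n_t\|$, for $|t|\leq\ell^\gamma$, are $O(\ell^{2\gamma})$. By temperedness, $\|Z_i\Omega\|_1$, $\|Z_i^*\Omega\|_1$ and the vacuum expectation value of any fixed monomial in $Z_i,Z_i^*$ are $O(\ell^{\nu\gamma})$.

For commuting symmetric operators $Y_1,\dots,Y_n$, with $n$ a power of two, repeated use of the Cauchy-Schwarz inequality gives $|\omega(Y_1\cdots Y_n)|\leq\prod_i\omega(Y_i^n)^{1/n}$. Apply this to the operators $A_i^*A_i$, or $A_iA_i^*$, supplemented by identities. For $B=A_2\cdots A_k$ we obtain
\[
\|B\Omega\|+\|B^*\Omega\|=O(\ell^{\nu\gamma}).
\]

We may assume $\theta_1=0$. Put $A=A_1-\omega(A_1)$. By \eqref{eq:spacelike} and \eqref{eq:loc}, $\alpha_{n_t}(A)$ commutes with $B$ for $|t|<\delta'$. The functions
\[
(B^*\Omega,e^{izP}A\Omega)\quad(\operatorname{Im}z\geq0),\qquad(A^*\Omega,e^{-izP}B\Omega)\quad(\operatorname{Im}z\leq0)
\]
therefore combine to a holomorphic function $f$ on the disc $|z|<\delta'$. The vectors $A\Omega$ and $A^*\Omega$ are orthogonal to $\Omega$, and $e^{-yP}U(\Lambda_\ell)=U(\Lambda_\ell)e^{-y\ell P}$. So Lemma \ref{lem:BDL} gives
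\[
|f(z)|\leq C\ell^{\nu\gamma}\,\big(\ell\,|\operatorname{Im}z|\big)^{-1/5}.
\]
Average the subharmonic function $\log|f|$ over the circle $|z|=\delta'/2$. It follows that $f(0)=\omega(A_1B)-\omega(A_1)\omega(B)$ is $O(\ell^{\nu\gamma-1/5})$. We conclude by induction on $k$.
\end{proof}

\subsection{Comparison with the Fock space}

Let $b_1,\dots,b_q$ be creators, and define $w:L^2(\TT)\otimes\CC^q\to\HH$ by $wf=\sum_pw_\ell(b_{p,\ell}\Omega)f_p$. We call $F\in C^\infty(\TT^k)\otimes(\CC^q)^{\otimes k}$ {\bf admissible} if it is supported in the $\delta$-separated points. For such $F$ we put
\[
WF=\frac{\ell^{k/2}}{\sqrt{k!}}\sum_{p_1,\dots,p_k}\int_{\TT^k}F_{p_1\dots p_k}(\theta)\;b_{p_1}(\theta_1)\cdots b_{p_k}(\theta_k)\Omega\;d\theta .
\]
This is a smooth vector of $\HH$. We compare it with the vector $\mathsf Sw^{\otimes k}F\in\Sym^k\HH$, where $\mathsf S$ is the projection onto the symmetric tensors.

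\begin{proposition}\label{prop:free}
For sufficiently small $\gamma$ the following hold as $\ell\to\infty$, uniformly in the admissible function $F$, whose $L^2$-norm is denoted by $\|F\|$.
\begin{itemize}\itemsep0mm
\item[$(a)$] $\|XWF\|=\|\mathsf SXw^{\otimes k}F\|+o(1)\|F\|$, for $X=1$ and for $X\in\X_\ell$.
\item[$(b)$] $JWF=W\big(\sum_j\mathsf m_jF\big)$, and $\|L_1WF\|\leq C\big(\|\mathsf LF\|+\|F\|\big)$.
\end{itemize}
\end{proposition}
\begin{proof}
$(a)$ Let first $X=1$. The quadratic form $\|WF\|^2-\|\mathsf Sw^{\otimes k}F\|^2$ has a matrix kernel with entries $\ell^k(G-G_0)$, where
\begin{align*}
G(\theta,\theta')&=\omega\big(B_k^*\cdots B_1^*B_1'\cdots B_k'\big),\\
G_0(\theta,\theta')&=\sum\nolimits_{\pi\in S_k}\prod\nolimits_i\omega\big(B_i^*B'_{\pi(i)}\big).
\end{align*}
Here $B_i=b_{p_i}(\theta_i)$ and $B_i'=b_{p_i'}(\theta_i')$, and both $\theta$ and $\theta'$ are $\delta$-separated. In particular the $B_i^*$ commute with each other, and so do the $B_i'$.

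Suppose that some $\theta_i$ has distance at least $10\ell^{\gamma-1}$ from all entries of $\theta'$, and let $\theta_j'$ be a nearest one. The others have distance at least $\delta/2$ from $\theta_i$. We can therefore move $B_i^*B_j'$ to the right end of the product in $G$. By Lemma \ref{lem:far}, $G$ is negligible, and so is every term of $G_0$.

Otherwise there is a permutation $\pi$ with $|\theta_i-\theta'_{\pi(i)}|<10\ell^{\gamma-1}$ for all $i$. Then $G=\omega\big(\prod_iB_i^*B'_{\pi(i)}\big)$ by locality, and the other permutations contribute negligibly to $G_0$. By Lemma \ref{lem:cluster}, $G-G_0=O(\ell^{\nu\gamma-1/5})$. When one of $\theta,\theta'$ is fixed, this case occurs on a set of measure $O(\ell^{k\gamma-k})$ in the other. By the Schur test, the quadratic form has norm $O(\ell^{(k+\nu)\gamma-1/5})$. This tends to zero for small $\gamma$.

To treat the generators, enlarge the family $b_p=(h_p,a_p)$ by the creators $(t^jh_p,[Y,a_p])$, where $0\leq j\leq2$ and $Y$ runs through a basis of $\fg$. Let $\widetilde b_{p'}$, $\widetilde w$ and $\widetilde W$ refer to the enlarged family. We choose $\gamma$ so small that the case $X=1$ holds for it as well. Since $\Ad n_t$ is a polynomial of degree two in $t$,
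\begin{equation}\label{eq:comm}
[Y,b_p(\theta)]=\sum\nolimits_{p'}c_{pp'}(\theta)\,\widetilde b_{p'}(\theta),\qquad|c_{pp'}(\theta)|\leq C\,\big\|\Ad(r_\theta\Lambda_\ell)^{-1}Y\big\|,
\end{equation}
for $Y\in\fg$. The coefficients are smooth in $\theta$. They are $O(1)$ for $Y\in\fz$ and $O(\ell^{1/2})$ for $Y\in\fm$. As $Y\Omega=0$, the Leibniz rule gives, for $X\in\X_\ell$,
\[
XWF=\widetilde W\widetilde F,\qquad Xw^{\otimes k}F=\widetilde w^{\otimes k}\widetilde F,
\]
with the same admissible function $\widetilde F$, and $\|\widetilde F\|\leq C\|F\|$. This proves $(a)$.

$(b)$ We have $[J,b(\theta)]=i\partial_\theta b(\theta)$, and the first formula follows by partial integration. Next,
\[
U(r_\theta\Lambda_\ell)^*\big(L_1-e^{-i\theta}J\big)U(r_\theta\Lambda_\ell)=e^{-i\theta}\big(L_0'+iD-\ell^{-1}K\big),
\]
which stays bounded in $\fg$. By \eqref{eq:comm} and partial integration, $L_1WF=W\mathsf LF+\widetilde W\widetilde F$ with $\widetilde F$ admissible and $\|\widetilde F\|\leq C\|F\|$. Finally, $W$ and $\widetilde W$ are uniformly bounded on admissible functions, by the case $X=1$ and Lemma \ref{lem:approx}.
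\end{proof}

\section{Multi-twist primaries and additivity of the twist}

From now on $\cP_\ell$ and $N_\ell$ refer to the representation $U$ of the given theory.

\begin{definition}
The pair $(\tau,\mu)$ is {\bf regular} if $\tau\neq d$, or if there is $\eps_0>0$ such that $N_\ell\big(\mu,(d-2,d-2+\eps_0)\big)=0$ for all large $\ell$.
\end{definition}

The following proposition is purely representation theoretic. It is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:almost}
Let $(\tau,\mu)$ be regular, and let $I$ be an open interval containing $\tau$. There is a constant $C$ such that, for all large $\ell$ and all smooth $\Psi\in\HH$ with $J\Psi=\ell\Psi$,
\[
\dist\big(\Psi,\cP_\ell(\mu,I)\big)^2\leq C\Big(\ell^{-1}\|L_1\Psi\|^2+\sum_{X\in\X_\ell}\|X\Psi\|^2\Big).
\]
\end{proposition}

\begin{theorem}\label{thm:main}
Consider a local conformal theory in $d\geq3$ dimensions. Let $\K\subset\Omega^\perp$ be a finite direct sum of irreducible subrepresentations of $U$, let $k\geq2$, and let $(\tau,\mu)$ be regular. Denote by $N_\ell^0$ the multiplicity in $\Sym^k\K$ of the irreducible representation of weight $(\ell,\mu)$ and twist $\tau$. Then there is a sequence $\eps_\ell\to0$ such that
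\[
N_\ell\big(\mu,(\tau-\eps_\ell,\tau+\eps_\ell)\big)\geq N_\ell^0-o(\ell^{k-2}).
\]
In particular, for $k=2$ the left-hand side is at least $N_\ell^0$ for all large $\ell$.
\end{theorem}
\begin{proof}
Fix an open interval $I\ni\tau$ and a small $\delta>0$. In this proof, constants $C$ are independent of $\delta$, and $\ell$ is large depending on all choices made.

Since $T\geq0$ on $\K$, the primary vectors of weight $(\ell,\mu)$ and twist $\tau$ in $\Sym^k\K$ lie in $\Q_\ell$. Let $V_\ell$ be the space of those that lie in $\Q_\ell^\delta$. By Lemma \ref{lem:count},
\begin{equation}\label{eq:dim}
\dim V_\ell\geq N_\ell^0-C\delta^{1/4}\ell^{k-2}.
\end{equation}
We shall construct an injective linear map $V_\ell\to\cP_\ell(\mu,I)$.

Let $M_\ell$ be the Fourier multiplier that acts on the component $(p_1,\dots,p_k)$ as $\prod_j(u/\kappa_{p_j})(\mathsf m_j/\ell)$. For a unit vector $v\in V_\ell$ put
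\[
F=\chi M_\ell v,\qquad F'=M_\ell\chi v .
\]
The function $F$ is admissible, and $\sum_j\mathsf m_jF=\ell F$. The $u/\kappa_p$ are fixed test functions and $\chi$ is smooth. Hence $\|[\chi,M_\ell]\|=O(\ell^{-1})$, while $M_\ell$, $[\mathsf L,M_\ell]$ and $[\mathsf L,\chi]$ are uniformly bounded. As $L_1v=0$, \eqref{eq:L} gives $\|\mathsf Lv\|\leq C$. So, with a constant $C_\delta$ depending on $\delta$,
\begin{equation}\label{eq:F}
\|F\|+\|\mathsf LF\|+\ell\,\|F-F'\|\leq C_\delta .
\end{equation}

Define $w_0:L^2(\TT)\otimes\CC^q\to\K_\tau$ by $w_0f=\sum_pw_\ell(\xi_p)f_p$. The vector $w_0^{\otimes k}F'$ lies in $\E_\ell$, and by Lemma \ref{lem:kappa} it equals $u_\ell\chi v+o(1)$. Lemmas \ref{lem:count} and \ref{lem:dec} now give
\[
\|X(w_0^{\otimes k}F'-v)\|\leq C\delta^{1/2},\qquad X\in\X_\ell\cup\{1\}.
\]
By Lemma \ref{lem:wave}, $\tn{w_0}\leq C$. Let $0<\eta<1$. By Lemma \ref{lem:approx}, applied to the vectors $e_p\in\HH$, there are creators $b_1,\dots,b_q$ such that $\tn{w-w_0}\leq\eta$ for large $\ell$. Replacing one tensor factor at a time and using \eqref{eq:F}, we get
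\[
\|X(w^{\otimes k}F-w_0^{\otimes k}F')\|\leq CC_\delta\,(\eta+\ell^{-1})
\]
for the same $X$. We choose $\eta$ with $C_\delta\eta\leq\delta^{1/2}$, and then $\gamma$ as in Proposition \ref{prop:free}. It follows that
\[
\|X(w^{\otimes k}F-v)\|\leq C\delta^{1/2},\qquad X\in\X_\ell\cup\{1\}.
\]

Now let $\Psi=WF$. The vector $v$ is symmetric and is annihilated by $\X_\ell$. So Proposition \ref{prop:free} and \eqref{eq:F} show that
\[
J\Psi=\ell\Psi,\qquad\|\Psi\|\geq1-C\delta^{1/2},\qquad\|X\Psi\|\leq C\delta^{1/2}\quad(X\in\X_\ell),
\]
and that $\|L_1\Psi\|$ is bounded in $\ell$. By Proposition \ref{prop:almost}, the distance of $\Psi$ from $\cP_\ell(\mu,I)$ is at most $C\delta^{1/2}$. All these estimates are uniform in $v$. If $\delta$ is small, the orthogonal projection of $\Psi$ onto $\cP_\ell(\mu,I)$ is therefore nonzero for every unit vector $v\in V_\ell$. This is the required injection.

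By \eqref{eq:dim}, and since $\delta$ is arbitrarily small,
\[
\liminf_{\ell\to\infty}\ \ell^{2-k}\big(N_\ell(\mu,I)-N_\ell^0\big)\geq0
\]
for every $I$. A diagonal argument yields the sequence $\eps_\ell$. For $k=2$ the error term can be dropped, because the multiplicities are integers.
\end{proof}

Suppose that $\K$ is generated from the vacuum by finitely many Wightman fields. Then the operators $a_p$ can be taken linear in these fields. The primaries just found then lie in the subrepresentation generated by products of $k$ of the fields, i.e., they occur in the corresponding operator products.

The bound cannot be improved. For a scalar generalized free field of irrational dimension, with one-particle space $\K$, different particle numbers give different twists, and only finitely many twists lie below a given value. If $\tau$ is a twist of $\Sym^k\K$, then $N_\ell(\mu,I)=N_\ell^0$ for every small interval $I\ni\tau$.

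We make the leading families explicit.

\begin{corollary}\label{cor:multi}
Let $\K_1,\dots,\K_s\subset\Omega^\perp$ be mutually orthogonal irreducible subrepresentations, with twists $\tau_i$ and weights $(\ell_i,\mu^{(i)})$. Let $k_i\geq1$ be integers with $k=\sum_ik_i\geq2$, and suppose that the pair
\[
\tau=\sum\nolimits_ik_i\tau_i,\qquad\mu=\sum\nolimits_ik_i\mu^{(i)}
\]
is regular. If $k\geq3$, the theory has at least
\[
\big(1-o(1)\big)\,\frac{\ell^{k-2}}{(k-2)!\;k_1!\cdots k_s!}
\]
primaries of weight $(\ell,\mu)$ and twist $\tau+o(1)$. If $k=2$, it has such a primary for every large $\ell$ when $s=2$, and for every large even $\ell$ when $s=1$.
\end{corollary}
\begin{proof}
Let $\D^{(i)}\subset\K_i$ be generated from the primary vector by $\Mob_+$. Every root vector of $\fn$ other than $L_1$ either lowers $T$ or commutes with $\Mob_+$, and so annihilates $\D^{(i)}$. Hence the vectors in $\bigotimes_i\Sym^{k_i}\D^{(i)}$ that are annihilated by $L_1$ are primary, with twist $\tau$ and transverse weight $\mu$. The number of those with $J=\sum_ik_i\ell_i+n$ is the coefficient of $x^n$ in
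\[
(1-x)\prod_{i=1}^s\prod_{j=1}^{k_i}(1-x^j)^{-1}.
\]
For $k=2$ this function is $(1-x)^{-1}$ or $(1-x^2)^{-1}$. For $k\geq3$ it has a pole of order $k-1$ at $x=1$, with leading coefficient $1/\prod_ik_i!$, and its other poles have order at most $k/2<k-1$. Apply Theorem \ref{thm:main} to $\K=\bigoplus_i\K_i$.
\end{proof}

Subleading families are covered in the same way. For instance, the product of two scalar representations with $\Delta_1,\Delta_2>(d-2)/2$ contains the twists $\Delta_1+\Delta_2+2n$, $n\geq0$, at every spin \cite{Do}, and Theorem \ref{thm:main} applies to each of them that is regular.

\begin{corollary}
Suppose that $\HH\neq\CC\Omega$ and that $U$ is a direct sum of irreducible representations, as is the case if $\Tr e^{-\beta H}<\infty$. Let $\Sigma$ be the closure of the set of twists occurring in $\Omega^\perp$.
\begin{itemize}\itemsep0mm
\item[$(a)$] $\Sigma+\Sigma\subset\Sigma\cup\{d\}$. If $(d,\mu)$ is regular for all $\mu$, then $\Sigma+\Sigma\subset\Sigma$.
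\item[$(b)$] For every $\beta>0$, $\Tr e^{-\beta T-sL_0}$ grows faster than any power of $1/s$ as $s\downarrow0$.
\end{itemize}
\end{corollary}
\begin{proof}
Part $(a)$ follows from Corollary \ref{cor:multi} with $k=2$, by taking closures. For $(b)$ take $k\geq3$ copies of one representation, with $k\tau_1\neq d$. The primaries of Corollary \ref{cor:multi} contribute at least a constant times $\sum_{\ell\geq\ell_0}\ell^{k-2}e^{-s\ell}$ to the trace. This is of order $s^{1-k}$, and $k$ is arbitrarily large.
\end{proof}

\section{Outlook: Towards the full spectrum at large spin}

The dimension of spacetime enters the independence of wave packets through the gap \eqref{eq:gap}. In two dimensions a stress-energy tensor has twist zero, and additivity indeed fails. The Ising model has a field of twist $1/8$, but no twists near $1/4$.

Our proof gives no rate for $\eps_\ell$, since the approximation in Lemma \ref{lem:RS} is not quantitative. For two constituents the predicted correction is of order $\ell^{-\tau_{\min}}$, where $\tau_{\min}$ is the lowest twist that they can exchange \cite{FKPS,KZ}. We also do not know whether the regularity assumption at $\tau=d$ can be removed.

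One may finally ask for a converse: is every family of primaries with bounded twist and unbounded spin a multi-twist family? The trace class condition of \cite{BDL,LMPR} does not ensure this. Take one generalized free field for each spin $\ell$, all with the same twist $\tau>d-2$. Then $e^{-\beta H}$ is trace class for every $\beta>0$, and yet the lowest twist occurs at every spin. A converse would need a further assumption, such as the existence of a stress-energy tensor, and would have to allow for constituents in charged sectors.

\appendix
\section{Appendix: Almost primary vectors of large spin}\label{app}

We recall two Casimir identities. On vectors of weight $(\ell,\mu)$, the Casimir operator of $\SO(d)$ equals
\begin{equation}\label{eq:casK}
c(\ell,\mu)+\sum\nolimits_EE^*E,\qquad c(\ell,\mu)=\ell(\ell+d-2)+c'(\mu).
\end{equation}
Here $E$ runs through the suitably normalized positive root vectors, and $c'(\mu)\geq0$ is the Casimir value of $\SO(d-2)$, an integer. The Casimir operator of $\C$ equals $H(H-d)-Q$ plus that of $\SO(d)$, where
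\[
Q=\sum\nolimits_{i=1}^dY_i^*Y_i
\]
and the $Y_i$ form an orthonormal basis of $\fp^-$ for a suitable invariant inner product. The operator $Q$ commutes with $H$ and $\SO(d)$. In the irreducible representation with lowest energy $\Delta_0$ and weight $(\ell_0,\mu_0)$, its value on vectors of energy $\Delta$ and $\SO(d)$-type $(\ell,\mu)$ is thus
\begin{equation}\label{eq:Q}
Q=\Delta(\Delta-d)-\Delta_0(\Delta_0-d)+c(\ell,\mu)-c(\ell_0,\mu_0).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:almost}]
We may assume $I=(\tau-\eps,\tau+\eps)$ with $\eps<1/2$. We also take $\eps<|\tau-d|/2$ if $\tau\neq d$, and $\eps<\eps_0$ if $\tau=d$. By direct integration it suffices to prove the inequality in almost every irreducible component of $U$, with a uniform constant. Fix a nontrivial component, with data $\Delta_0$ and $(\ell_0,\mu_0)$. Let $R^2$ denote the expression in parentheses on the right-hand side.

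{\it Weights.} Let $\psi$ be the projection of $\Psi$ onto $T\in I$ and $J_a=\mu_a$, $a\geq2$. Then $\|\Psi-\psi\|\leq CR$, and $\|Y\psi\|\leq\|Y\Psi\|$ for every root vector $Y$. If $\psi\neq0$, it is an eigenvector of $H$ with an eigenvalue $\Delta=\ell+t$, $t\in I$.

{\it Rotations.} Write $\psi=\psi_0+\psi_1+\psi_2$ according to $\SO(d)$-types. Here $\psi_0$ has type $(\ell,\mu)$, the vector $\psi_1$ collects the types $(\ell,\mu')$ with $\mu'\neq\mu$, and $\psi_2$ collects the types with first entry greater than $\ell$. For the latter, the Casimir value exceeds $c(\ell,\mu)$ by at least $2\ell-C$. So \eqref{eq:casK} gives
\[
(2\ell-C)\|\psi_2\|^2\leq\sum\nolimits_E\|E\psi\|^2\leq C\ell R^2 .
\]
The vectors with $J=\ell$ in $V_{(\ell,\mu')}$ form the $\SO(d-2)$-module of highest weight $\mu'$. If it contains the weight $\mu\neq\mu'$, then $c'(\mu')\geq c'(\mu)+1$. The analogue of \eqref{eq:casK} for $\SO(d-2)$ therefore gives $\|\psi_1\|\leq CR$.

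Thus $\|\Psi-\psi_0\|\leq CR$. The operator $Q$ commutes with $\SO(d)$, and by \eqref{eq:sl2} the operator $L_1'$ is bounded on the spectral subspace $T\leq\tau+1$, with a bound depending only on $\tau$. Hence
\begin{equation}\label{eq:psi0}
\ell^{-1}(\psi_0,Q\psi_0)+\|L_1'\psi_0\|^2\leq CR^2 .
\end{equation}

{\it Descendants.} Suppose $\psi_0\neq0$, and let $n=\Delta-\Delta_0$. If $n=0$, then $\psi_0$ is primary and we are done. For $n\geq1$ we show that the left-hand side of \eqref{eq:psi0} is at least a positive constant times $\|\psi_0\|^2$. This gives $\|\Psi\|\leq CR$ and completes the proof.

The type $(\ell,\mu)$ occurs in $\Sym^n(\CC^d)\otimes V_{(\ell_0,\mu_0)}$, so it differs from $(\ell_0,\mu_0)$ by a weight of $\Sym^n(\CC^d)$. With $j=\ell_0-\ell$ and $\tau_0=\Delta_0-\ell_0$, we therefore have
\[
|j|+|\mu-\mu_0|_1\leq n,\qquad n+j=t-\tau_0\leq\tau+1 .
\]
In particular $\mu_0$ ranges over a bounded set. There are three cases.

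If $j<0$, then \eqref{eq:Q} gives $Q\geq n(\Delta+\Delta_0-d)-C\geq\ell-C$.

If $0\leq j<n$, then $n$ is bounded, and $Q=2\ell(n-j)+O(1)\geq\ell$ for large $\ell$.

If $j=n$, then $\mu_0=\mu$, and \eqref{eq:Q} becomes
\[
Q=2n\big(\tau_0-(d-2)+n-1\big).
\]
For $n\geq2$ this is at least $4$, by Proposition \ref{prop:unit}. For $n=1$ it equals $2(t-d)$, and it is strictly positive because $\fp^-$ does not annihilate $\psi_0$. If $\tau\neq d$, it is then at least $|\tau-d|$. If $\tau=d$, the component has weight $(\ell+1,\mu)$ and twist in $(d-2,d-2+\eps_0)$. By regularity, such components form a null set for large $\ell$. So in the third case $Q$ is bounded below by a positive constant.

It remains to compare $Q$ with $\|L_1'\psi_0\|^2$ in this case. Let $V\simeq V_{(\ell,\mu)}$ be generated from $\psi_0$ by $\SO(d)$, and consider the intertwiner $Y\otimes\phi\mapsto Y\phi$ on $\fp^-\otimes V$. Its range has energy $\Delta_0+n-1$, where every $\SO(d)$-type has first entry at least $\ell_0-(n-1)=\ell+1$. The only such type in $\fp^-\otimes V$ is $(\ell+1,\mu)$. It occurs once, with highest vector $L_1'\otimes\psi_0$. The intertwiner is therefore $\rho$ times an isometry on this summand, for some $\rho\geq0$, and vanishes on the others. Computing its Hilbert-Schmidt norm, we find
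\[
Q\dim V=\rho^2\dim V_{(\ell+1,\mu)}\leq\rho^2\,d\,\dim V .
\]
Normalizing $L_1'$ to a unit vector of $\fp^-$, we conclude that $\|L_1'\psi_0\|^2=\rho^2\|\psi_0\|^2\geq d^{-1}Q\|\psi_0\|^2$.
\end{proof}

\end{document}
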